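# Super-expanders from low-rank matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short, self-contained proof that super-expanders exist. The graphs are iterated zigzag products of Cayley graphs generated by low-rank matrices over $\mathbb F_2$. They are expanders with respect to every super-reflexive Banach space, and in fact every Banach space of nontrivial type. The only analytic tools are the triangle inequality and Jensen's inequality.

## 1. Introduction

We follow the conventions of Mendel and Naor [MN10]. Graphs are finite and undirected. Loops and multiple edges are allowed, and a loop adds $1$ to the degree. For a $d$-regular graph $G$ on $V$, let $A_G$ be its adjacency matrix divided by $d$. For a Banach space $X$, let $\gamma_+(G,X)$ be the least $\gamma\in[0,\infty]$ such that all $f,g:V\to X$ satisfy
$$
\frac1{|V|^2}\sum_{u,v\in V}\|f(u)-g(v)\|^2\le\frac{\gamma}{|V|}\sum_{u,v\in V}A_G(u,v)\,\|f(u)-g(v)\|^2 .
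$$

A Banach space is *super-reflexive* if it has an equivalent uniformly convex norm. It is *B-convex* if there are $k\in\mathbb N$ and $\delta>0$ such that all unit vectors $x_1,\dots,x_k$ satisfy
$$
\min_{\pm}\Big\|\frac1k\sum_{i=1}^k\pm x_i\Big\|\le1-\delta. \tag{1}
$$
B-convexity is equivalent to nontrivial type and to $K$-convexity (see [Pi]), but we do not use these equivalences.

**Theorem.** *There is an explicit sequence of $9$-regular graphs $G_n$, with $|V(G_n)|\to\infty$, such that*
$$
\sup_n\gamma_+(G_n,X)<\infty
$$
*for every B-convex Banach space $X$, and hence for every super-reflexive one. The same holds with degree $3$ in place of $9$.*

To see that the super-reflexive case follows, note that a uniformly convex norm satisfies (1) with $k=2$: for unit vectors $x,y$, either $\|x-y\|<\frac12$ or $\|\frac{x+y}2\|\le1-\delta$. Passing to an equivalent norm changes $\gamma_+$ by a bounded factor. The super-reflexive case in degree $9$ is the main theorem of [MN10].

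### Previous proofs

Two approaches were known.

The first uses rigidity of higher-rank groups. Lafforgue constructed the first super-expanders from strong Banach property (T) for $\mathrm{SL}_3$ over non-Archimedean local fields [La08]. He then extended the result to all spaces of nontrivial type [La09], and Liao [Li] treated other groups. Oppenheim [Op] proved Banach property (T) for $\mathrm{SL}_3(\mathbb Z)$ with respect to super-reflexive spaces, using averages over Heisenberg subgroups and bounded generation. De Laat and de la Salle [LS] extended this to all higher-rank lattices. Warped cones turn such groups into further examples; see [Sa].

The second approach is the zigzag construction of Mendel and Naor [MN10, MN14], which covers super-reflexive spaces. It has three substantial parts:

- base graphs built from good codes, Pisier's theorem on holomorphic semigroups [Pi] and a harmonic measure estimate;
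- a nonlinear spectral calculus, based on Pisier's renorming theorem, martingale inequalities and metric Markov cotype;
- a diagonal argument that makes the graphs independent of $X$.

### What is new

The existence statement is due to Lafforgue. The construction and the proof given here are new, and they rest on two observations.

1. Low-rank matrices give base graphs whose averaging operator is very close, in $X$-valued norm, to that of the complete graph. This is proved by changing one matrix entry at a time (Lemma 2).
2. Such errors add under zigzag products, and for these base graphs they are summable. We can therefore start with a trivial graph of huge degree and repeatedly reduce the degree. Graph powers are never taken, so no spectral calculus is needed. No parameter depends on $X$, so no diagonal argument is needed.

To my knowledge, this is also the first construction of expanders for all spaces of nontrivial type that does not come from group rigidity.

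The other ingredients are known, and we prove them in full. Lemma 1 follows from Bourgain's Hausdorff–Young inequality [Bo]. Using Fourier decay to compare averaging operators is Lafforgue's idea [La08, La09]. Changing one entry at a time is the hybrid argument from pseudorandomness, as in [NW]. The zigzag product and the scalar form of (5) are due to Reingold, Vadhan and Wigderson [RVW]. Inequality (6), Lemma 3(b) with a different constant, and the use of cycles to reach degrees $9$ and $3$ appear in [MN10].

## 2. Notation

Fix a Banach space $X\neq\{0\}$ and drop it from the notation. For a finite set $V$ and $f:V\to X$, put $\|f\|_2^2=\mathbb E_v\|f(v)\|^2$, where $v$ is uniform in $V$. A real $V\times V$ matrix $M$ acts by $Mf(u)=\sum_vM(u,v)f(v)$, and $\|M\|$ always denotes its operator norm on these $X$-valued functions.

Doubly stochastic matrices have norm at most $1$, by Jensen's inequality. Also, $\|M\otimes I\|=\|I\otimes M\|\le\|M\|$, as one sees by fixing the other variable.

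Let $J=J_V$ be the matrix with all entries $1/|V|$, so that $Jf$ is the mean of $f$. For a regular graph $G$, put
$$
\lambda(G)=\|A_G-J\|.
$$

## 3. The base graphs

For $f:\mathbb F_2^\ell\to X$, the Walsh transform is $F_\ell f(a)=\mathbb E_b(-1)^{a\cdot b}f(b)$.

**Lemma 1.** *If $X$ satisfies (1), there is $\beta<1$ such that $\|F_\ell\|\le\beta^{\lfloor\ell/k\rfloor}$ for all $\ell$.*

*Proof.* Let $\beta$ be the least constant such that all $x_1,\dots,x_k\in X$ satisfy
$$
\mathbb E_{a\in\mathbb F_2^k}\Big\|\frac1k\sum_i(-1)^{a_i}x_i\Big\|^2\le\frac{\beta^2}k\sum_i\|x_i\|^2. \tag{2}
$$
Normalize so that $\frac1k\sum\|x_i\|^2=1$. Each of the $2^k$ signed averages has norm at most $s=\frac1k\sum\|x_i\|\le1$, so $\beta\le1$. If $\beta=1$, then all $2^k$ norms tend to $1$ along some sequence of normalized tuples. Along that sequence, $\frac1k\sum(\|x_i\|-1)^2=2-2s\to0$, so the unit vectors $x_i/\|x_i\|$ eventually violate (1). Hence $\beta<1$.

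Let $e_1,\dots,e_k$ be the standard basis of $\mathbb F_2^k$. Substituting $b+e_i$ for $b$ in the definition of $F_k$ and averaging over $i$ gives
$$
F_kf(a)=\mathbb E_b\,(-1)^{a\cdot b}\,\frac1k\sum_i(-1)^{a_i}f(b+e_i).
$$
By Jensen's inequality and (2),
$$
\|F_kf\|_2^2\le\mathbb E_b\,\mathbb E_a\Big\|\frac1k\sum_i(-1)^{a_i}f(b+e_i)\Big\|^2\le\beta^2\|f\|_2^2.
$$
Finally, $\|F_\ell\|\le1$ for all $\ell$, and $F_{\ell+k}=(F_\ell\otimes I)(I\otimes F_k)$ gives $\|F_{\ell+k}\|\le\beta\|F_\ell\|$. ∎

For $r,\ell\ge1$, let $H(r,\ell)$ be the following Cayley graph on the additive group of $r\times r$ matrices over $\mathbb F_2$. It has one generator
$$
Z=(a_i\cdot b_j)_{i,j=1}^r
$$
for each choice of vectors $a_1,\dots,a_r,b_1,\dots,b_r\in\mathbb F_2^\ell$. Thus the generators are the matrices of rank at most $\ell$, with multiplicities.

The graph has $2^{r^2}$ vertices and degree $2^{2r\ell}$. It is undirected because $Z=-Z$. Every matrix unit is a generator, and so is $0$. Hence the graph is connected and has loops.

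**Lemma 2.** $\lambda(H(r,\ell))\le r^2\|F_\ell\|$.

*Proof.* Let $T_zf(x)=f(x+z)$. These operators are isometries, and $T_{y+z}=T_yT_z$. Choose the vectors $a_i,b_j$ independently and uniformly, and let $U$ be an independent uniform matrix. Then
$$
A_{H(r,\ell)}=\mathbb E\,T_Z,\qquad J=\mathbb E\,T_U.
$$
Order the $r^2$ matrix positions. Let $Z_t$ agree with $U$ in the first $t$ positions and with $Z$ in the others. Since $Z_0=Z$ and $Z_{r^2}=U$, it suffices to prove that
$$
\|\mathbb E\,T_{Z_{t-1}}-\mathbb E\,T_{Z_t}\|\le\|F_\ell\|\qquad(1\le t\le r^2). \tag{3}
$$

Let $(i,j)$ be the $t$-th position, and let $e$ be the matrix unit at that position. Fix all random variables except $a=a_i$, $b=b_j$ and $u=U_{ij}$. By convexity of the norm, it suffices to prove (3) under each such conditioning.

The vector $a$ affects only row $i$, and $b$ affects only column $j$. So no entry other than $(i,j)$ depends on both, and there are matrix-valued functions $p,q$ with
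$$
Z_{t-1}=p(a)+q(b)+(a\cdot b)\,e,\qquad Z_t=p(a)+q(b)+u\,e.
$$
Checking the two values of $a\cdot b$ shows that
$$
T_{(a\cdot b)e}-\mathbb E_uT_{ue}=(-1)^{a\cdot b}\,\frac{I-T_e}2.
$$
Given $f$, put $h=\frac12(f-T_ef)$ and $\Phi(b,x)=h(x+q(b))$. Then $\|\Phi\|_2=\|h\|_2\le\|f\|_2$, and
$$
\begin{aligned}
\big\|(\mathbb E\,T_{Z_{t-1}}-\mathbb E\,T_{Z_t})f\big\|_2^2
&=\big\|\mathbb E_a\,T_{p(a)}\,\mathbb E_b(-1)^{a\cdot b}\,T_{q(b)}h\big\|_2^2\\
&\le\mathbb E_a\big\|\mathbb E_b(-1)^{a\cdot b}\,T_{q(b)}h\big\|_2^2\\
&=\|(F_\ell\otimes I)\Phi\|_2^2\;\le\;\|F_\ell\|^2\|f\|_2^2 .
\end{aligned}
$$
This proves (3). ∎

## 4. Poincaré constants and zigzag products

Everything in this section holds for every Banach space. For a $V\times V$ matrix $M$, put
$$
\mathcal E_M(f,g)=\frac1{|V|}\sum_{u,v}M(u,v)\|f(u)-g(v)\|^2 .
$$
Write $M\preceq N$ if $\mathcal E_M(f,g)\le\mathcal E_N(f,g)$ for all $f,g$. Thus $\gamma_+(G)$ is the least $\gamma$ with $J\preceq\gamma A_G$. An entrywise inequality $M\le N$ implies $M\preceq N$.

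The relation $\preceq$ is preserved by tensoring with an identity matrix: sum over the extra variable. It is preserved by left or right multiplication by a permutation matrix: permute the values of $f$ or of $g$. By linearity in $M$, it is also preserved by left or right multiplication by an average of permutation matrices.

**Lemma 3.** *Let $G$ be a regular graph and let $A=A_G$.*

*(a) For odd $L$ we have $A^L\preceq L^2A$. Consequently, $\gamma_+(G)<\infty$ if $G$ is connected and not bipartite.*

*(b) If $\lambda(G)\le\frac12$, then $\gamma_+(G)\le36$.*

*Proof.* (a) Let $v_0,\dots,v_L$ be the random walk started at a uniform vertex. Since $A$ is symmetric, each consecutive difference in the sequence
$$
f(v_0),\ g(v_1),\ f(v_2),\ \dots,\ g(v_L)
$$
has mean squared norm $\mathcal E_A(f,g)$. The triangle inequality gives $A^L\preceq L^2A$. If $G$ is connected and not bipartite, then all entries of $A^L$ are positive for some odd $L$. Hence $J\le cA^L$ entrywise for some $c$.

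(b) Put $\varepsilon=\mathcal E_A(f,g)^{1/2}$ and $\mu=\max\{\|f-Jg\|_2,\|g-Jf\|_2\}$. Jensen's inequality gives $\|f-Ag\|_2\le\varepsilon$. Since $A-J$ annihilates constants,
$$
f-Jg=(f-Ag)+(A-J)(g-Jf).
$$
Thus $\|f-Jg\|_2\le\varepsilon+\mu/2$. The same holds with $f$ and $g$ exchanged, so $\mu\le2\varepsilon$. Also, $\|Jg-Jf\|\le\|g-Jf\|_2\le\mu$. Writing
$$
f(u)-g(v)=(f(u)-Jg)+(Jg-Jf)+(Jf-g(v)),
$$
we obtain $\mathcal E_J(f,g)^{1/2}\le3\mu\le6\varepsilon$. ∎

We now recall the zigzag product. Let $G$ be a $D$-regular graph on $V$, and let $H$ be a $d$-regular Cayley graph on a group $W$ of order $D$. Label the $D$ edges at each vertex of $G$ by the elements of $W$, in any way. Then $V\times W$ is the set of half-edges of $G$, where a loop is a single half-edge. Let $R$ be the permutation matrix of the involution that swaps the two halves of each edge and fixes each loop. Put
$$
P=I\otimes J_W,\qquad Q=I\otimes A_H.
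$$
Both $P$ and $Q$ are averages of permutation matrices.

The matrix $d^2QRQ$ is symmetric, has nonnegative integer entries, and has row sums $d^2$. It is therefore the adjacency matrix of a $d^2$-regular graph on $V\times W$. This graph is the *zigzag product*, which we denote by $G\diamond H$.

The entries in the $(u,v)$ block of $R$ sum to $D\,A_G(u,v)$. Passing from $R$ to $PRP$ replaces each entry by the average of its block. Hence
$$
PRP=A_G\otimes J_W. \tag{4}
$$

**Lemma 4.** *For $G$ and $H$ as above,*
$$
\lambda(G\diamond H)\le\lambda(G)+2\lambda(H), \tag{5}
$$
$$
\gamma_+(G\diamond H)\le\gamma_+(G)\,\gamma_+(H)^2. \tag{6}
$$

*Proof.* By (4),
$$
QRQ-J_{V\times W}=(Q-P)RQ+PR(Q-P)+\big((A_G-J_V)\otimes I\big)P.
$$
The operators $P,Q,R$ are contractions, and $\|Q-P\|\le\lambda(H)$. This proves (5).

For (6), we may assume that both constants on the right are finite. Use $J_V\preceq\gamma_+(G)A_G$ and (4), and then use $P\preceq\gamma_+(H)Q$ twice:
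$$
\begin{aligned}
J_{V\times W}=(J_V\otimes I)P&\preceq\gamma_+(G)\,PRP\\
&\preceq\gamma_+(G)\gamma_+(H)\,QRP\\
&\preceq\gamma_+(G)\gamma_+(H)^2\,QRQ.
\end{aligned}
$$
This proves (6). ∎

## 5. Proof of the theorem

**The graphs.** Put $N_j=2^{4^{j+4}}$ for $j\ge0$. Let $H_0$ be the Cayley graph of $\mathbb Z/N_0\mathbb Z$ with generators $-1,0,1$. For $j\ge1$, let
$$
H_j=H(2^{j+4},\,2^j).
$$
Each $H_j$ has $N_j$ vertices. For $j\ge1$, the square of its degree is
$$
2^{4\cdot2^{j+4}\cdot2^j}=2^{4^{j+3}}=N_{j-1}.
$$

Fix $n\ge1$. Let $G_{n,n}$ be the graph with one vertex and $N_{n-1}$ loops, and define
$$
G_{n,j}=G_{n,j+1}\diamond H_j\qquad(j=n-1,\dots,1,0).
$$
Each product is defined, because $G_{n,j+1}$ is $N_j$-regular. The graph $G_n=G_{n,0}$ is $9$-regular and has $N_0N_1\cdots N_{n-1}$ vertices. It does not depend on $X$.

**The estimate.** Let $X$ be B-convex. By Lemmas 1 and 2,
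$$
\lambda(H_j)\le4^{j+4}\beta^{\lfloor2^j/k\rfloor}\qquad(j\ge1).
$$
These numbers are summable, so there is $m=m(X)\ge1$ with $\sum_{j\ge m}\lambda(H_j)\le\frac14$.

Put $t=\min(m,n)$. Since $\lambda(G_{n,n})=0$, repeated use of (5) gives
$$
\lambda(G_{n,t})\le2\sum_{j=t}^{n-1}\lambda(H_j)\le\frac12 .
$$
By Lemma 3(b), $\gamma_+(G_{n,t})\le36$. Applying (6) to the remaining $t$ products gives
$$
\gamma_+(G_n)\le36\prod_{j=0}^{t-1}\gamma_+(H_j)^2 .
$$
Each $H_j$ is connected and has loops, so each factor is finite by Lemma 3(a). Since $t\le m$, the right side is bounded independently of $n$. This proves the theorem in degree $9$.

**Degree 3.** Let $C$ be the $9$-cycle, for which $\gamma_+(C)<\infty$ by Lemma 3(a). Let $Q$ and $R$ be the matrices in the definition of $G_n\diamond C$. Then $2Q+R$ is the adjacency matrix of a $3$-regular graph $G_n'$ with $9|V(G_n)|$ vertices. Its normalized adjacency matrix $A'$ satisfies $(A')^3\ge\frac4{27}QRQ$ entrywise. By Lemma 3(a), $QRQ\preceq\frac{243}4A'$. Hence, by (6),
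$$
\gamma_+(G_n')\le61\,\gamma_+(G_n\diamond C)\le61\,\gamma_+(C)^2\,\gamma_+(G_n),
$$
which is bounded independently of $n$. ∎
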